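\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\hd{\dim_{\mathcal H}}
\def\eps{\epsilon}
\def\side{\operatorname{side}}
\def\dist{\operatorname{dist}}
\def\lu{\underline u}
\def\lv{\underline v}
\def\uu{\overline u}
\def\uv{\overline v}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Similar point configurations in thin sets]{Similar point configurations in thin sets:\\ the sharp threshold in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge2$ be even and let $E\subset\R^d$ be compact with $\hd(E)>d/2$. We prove that, for every $r>0$ and $k\ge1$, the set $E$ contains two disjoint $(k+1)$-point configurations that are similar with ratio $r$. The exponent $d/2$ cannot be lowered for any $k$ or $r$. The previous thresholds were $(\sqrt{13}-1)/2$ in the plane and $d^2/(2d-1)$ in higher dimensions. We obtain this by proving Mattila's intersection conjecture for pairs of sets of dimension greater than $d/2$, with $d$ even. We also show, for every $d\ge2$, that $\hd(A-\theta B)\ge\min\{\hd A+\hd B,d\}$ for almost every rotation $\theta$. The sharp threshold for similar configurations in odd dimensions remains open.
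\end{abstract}

\maketitle

\section{Introduction}

Theorems of Furstenberg, Katznelson and Weiss \cite{FKW}, Bourgain \cite{B} and Ziegler \cite{Z} locate all large dilates of a given finite configuration, exactly or approximately, in sets of positive upper density. In a compact set $E\subset\R^d$ of measure zero a given shape need not occur at all. Greenleaf, Iosevich and Mkrtchyan \cite{GIM} instead prescribed the scaling factor $r$ and let the shape vary. They worked above the dimension at which the natural measure $\nu_k$ on the $(k+1)$-point configurations of $E$ has an $L^2$ density. There they showed that, for each $r>0$, the configurations having an $r$-scaled copy in $E$ form a set of positive $\nu_k$-measure. The available thresholds, such as $\frac{dk+1}{k+1}$, tend to $d$ as $k\to\infty$.

Bhowmik, Greenleaf, Iosevich, Mkrtchyan and Rakhmonov \cite{BGIMR} obtained the existence of similar configurations, for all $k$, under the condition
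\[
\hd(E)>\frac{d^2}{2d-1}=\frac d2+\frac14+\frac1{8d-4}.
\]
This exponent comes from the spherical decay estimates of Wolff \cite{W} and Du and Zhang \cite{DZ}, and it also governs Mattila's intersection theorems \cite{M22,M24}. In the plane it equals $4/3$, and Pham, Shen and Tran \cite{PST} recently lowered it to $(\sqrt{13}-1)/2=1.302\ldots$. Over finite fields the corresponding exponent is $d/2$ \cite{BR}. Our aim is to reach $d/2$ in Euclidean space.

\begin{definition}
Let $k\ge1$ and $r>0$. An \emph{$r$-similar pair} of $(k+1)$-point configurations in $E$ consists of $2(k+1)$ distinct points $x^1,\dots,x^{k+1},y^1,\dots,y^{k+1}\in E$ such that $y^j=r\theta x^j+z$ for all $j$, for some $\theta\in O(d)$ and $z\in\R^d$.
\end{definition}

Throughout, $d\theta$ is the Haar probability measure on $O(d)$. Our main results are the following.

\begin{theorem}\label{main}
Let $d\ge2$ be even and let $E\subset\R^d$ be compact with $\hd(E)>d/2$. Then $E$ contains $r$-similar pairs of $(k+1)$-point configurations for every $r>0$ and $k\ge1$. Moreover, for all $r,\eps>0$ and almost every $\theta\in O(d)$,
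\[
\hd\{x\in E:\ r\theta x+z\in E\}\ge 2\hd(E)-d-\eps
\]
for a set of $z\in\R^d$ of positive Lebesgue measure.
\end{theorem}

\begin{theorem}\label{sharp}
For every $d\ge2$ and $r>0$ there is a compact $E\subset\R^d$ with $\hd(E)=d/2$ that contains no $r$-similar pair of $(k+1)$-point configurations for any $k\ge1$.
\end{theorem}

Theorem \ref{main} comes from an intersection theorem for two different sets.

\begin{theorem}\label{inter}
Let $d\ge2$ be even, let $A,B\subset\R^d$ be Borel sets with $\hd A,\hd B>d/2$, and let $\eps>0$. Then for almost every $\theta\in O(d)$,
\[
\hd\big(A\cap(\theta B+z)\big)\ge\hd A+\hd B-d-\eps
\]
for a set of $z\in\R^d$ of positive Lebesgue measure.
\end{theorem}

This conclusion is conjectured to hold whenever $\hd A+\hd B>d$; see \cite[(1.8)]{Msurvey}. Mattila \cite{M85} proved it when, in addition, one of the dimensions exceeds $(d+1)/2$. The first half of our proof works in all dimensions and gives the next result. Its planar case is due to Pham, Shen and Tran \cite{PST}, and partial results for general $d$ are in \cite{M22}.

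\begin{theorem}\label{dimthm}
Let $d\ge2$ and let $A,B\subset\R^d$ be nonempty Borel sets. Then $\hd(A-\theta B)\ge\min\{\hd A+\hd B,\,d\}$ for almost every $\theta\in O(d)$.
\end{theorem}

\begin{remark}
We have not been able to prove Theorem \ref{main} for odd $d$; see Section \ref{sec open}. As in \cite{BGIMR}, the theorem concerns existence and the size of intersections. It asserts neither the positivity of $\nu_k$ obtained in \cite{GIM} at the higher threshold, nor affine independence of the points. Falconer's distance conjecture \cite{F}, which has the same critical exponent, was recently settled in \cite{OAI}. We do not use that work.
\end{remark}

\begin{remark}
The two deep inputs are the Kakeya theorem of Wang and Zahl \cite{WZ} and the Furstenberg set theorem of Ren and Wang \cite{RW}. Applying the former to the lines of Elekes and Sharir \cite{ES} is the method of \cite{PST} in the plane. For $d\ge3$ we apply it to planar rotations, and a new argument is needed to exclude concentration in slabs. To pass from full dimension to positive measure, we use high-frequency orthogonality as in Guth, Solomon and Wang \cite{GSW}. This gains a power unless typical intersections lie near lines, and we rule that out with \cite{RW}. We also borrow the linearization of distances across scales from Keleti and Shmerkin \cite{KS}, and a pointwise style of argument from Lutz and Stull \cite{LS}. A reduction of higher-dimensional projection problems to planar ones appears, over prime fields, in Gan \cite{G}. Theorem \ref{sharp} adapts constructions of Falconer \cite{F}, Keleti \cite{K} and M\'ath\'e \cite{Ma}; the last covers rational $r^2$.
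\end{remark}

\section{Proofs of Theorems \ref{main} and \ref{sharp}}

We first deduce Theorem \ref{main} from Theorem \ref{inter}. Let $d/2<s<\hd(E)$. Restricting an $s$-Frostman measure on $E$ to two disjoint balls gives disjoint compact sets $E_1,E_2\subset E$ of dimension at least $s$. Apply Theorem \ref{inter} to $A=E_1$ and $B=rE_2$, with $s$ close to $\hd(E)$ and $\eps$ small. For the resulting $(\theta,z)$, the set $\{x\in E_2:r\theta x+z\in E_1\}$ has the required dimension and is infinite. Any $k+1$ of its points, together with their images, form an $r$-similar pair.

For Theorem \ref{sharp} it suffices to avoid $|x-y|=r|x'-y'|$ with $x,y,x',y'$ distinct. We construct $E\subset[0,1]^d$ as a decreasing intersection of finite unions of disjoint closed cubes. At each stage after the first we treat one ordered quadruple $(Q_1,Q_2,Q_3,Q_4)$ of distinct cubes from a common earlier generation, in such an order that every quadruple is eventually treated. Choose a unit vector $e$ with $e\cdot(x-y)\ge c>0$ on $Q_1\times Q_2$. Put $\eta=r/(4\sqrt d)$, and let $q$ be very large. Replace each current cube by all the cubes of side $q^{-2}/\log q$ contained in it whose centers lie in
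\[
r(q^{-1}\Z^d+\eta q^{-2}e)\ \text{ inside }Q_1,\qquad rq^{-1}\Z^d\ \text{ inside }Q_2,\qquad q^{-1}\Z^d\ \text{ elsewhere}.
\]
(At the first stage use $q^{-1}\Z^d$ throughout.) If $x,y,x',y'$ lie in the surviving parts of $Q_1,\dots,Q_4$, then as $q\to\infty$,
\[
q^2\big(r^{-2}|x-y|^2-|x'-y'|^2\big)\in\Z+\frac{e\cdot(x-y)}{2\sqrt d}+o(1).
\]
The fraction lies in $[c/(2\sqrt d),1/2]$, so the left side does not vanish.

Each generation has $O(q^d)$ cubes, so $\hd E\le d/2$. Divide mass equally among children, and take each $q$ so large that the new cubes have mass at most $q^{-d}\log q$. Consider a ball whose radius $\rho$ lies between the side of the children and the side $\rho_0$ of their parents. Its mass is bounded by a constant times the largest mass of a child plus $(\rho/\rho_0)^d$ times the largest mass of a parent. This is $O_s(\rho^s)$ for every $s<d/2$, so $\hd E=d/2$. \qed

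\section{Proofs of Theorems \ref{inter} and \ref{dimthm}}

Let $\mu_1,\mu_2$ be measures of mass at most one on $[0,1)^d$. Put $\mu=\mu_1\times\mu_2$ and $\pi_\theta(x,y)=x-\theta y$. The scales $\delta,\rho$ are dyadic. Fix $\phi$ with $\widehat\phi\in C_0^\infty(\R^d)$ equal to $1$ near the origin, and set $\phi_\delta=\delta^{-d}\phi(\cdot/\delta)$ and $\psi_\delta=\phi_\delta-\phi_{2\delta}$. Both theorems follow from two estimates, which are uniform in the measures.

\begin{proposition}\label{bounded}
Let $d\ge2$ and $\eps>0$. There is $\eta>0$ such that the following holds for all small $\delta$, all $\rho\in[\delta,1]$ and all $\kappa>0$. Suppose that $\mu(Q)\le\kappa\side(Q)^d$ for the dyadic cubes $Q\subset\R^{2d}$ with $\delta\le\side(Q)\le\rho$. Then there are sets $Z_\theta$, jointly Borel, with $\int\mu(Z_\theta)\,d\theta\le\delta^\eta$ and
\[
\mu\{w\in Q\setminus Z_\theta:\ |\pi_\theta w-z|\le\delta\}\le\kappa\,\delta^{d-\eps}
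\]
for all $\theta$, all $z$ and all dyadic $Q$ of side $\rho$.
\end{proposition}

\begin{proposition}\label{decay}
Let $d$ be even and $d/2<s\le d$. There is $c>0$ such that, for all small $\delta$, if $\mu_i(Q)\le\side(Q)^s$ for $i=1,2$ and all dyadic $Q\subset\R^d$, then
\[
\int\|(\pi_\theta\mu)*\psi_\delta\|_{L^1}\,d\theta\le\delta^c .
\]
\end{proposition}

For both theorems we may assume, after translating and dilating, that nonzero measures $\mu_1,\mu_2$ are supported on compact subsets of $A,B$ in $[0,1)^d$. We may also assume that $\mu_i(Q)\le\side(Q)^{s_i}$, with $s_1,s_2$ as close as we like to $\hd A,\hd B$.

For Theorem \ref{dimthm}, put $s=\min\{s_1+s_2,d\}$ and use Proposition \ref{bounded} with $\rho=1$ and $\kappa=\delta^{s-d}$. For almost every $\theta$, the masses $\mu(Z_\theta)$ are summable over $\delta$. Deleting these sets for all sufficiently small $\delta$ leaves a nonzero measure whose image under $\pi_\theta$ gives mass $O(\delta^{s-\eps})$ to $\delta$-balls. Hence $\hd(A-\theta B)\ge s-\eps$.

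For Theorem \ref{inter}, put $\gamma=s_1+s_2-d$ and $\lambda_{Q,\theta}=\pi_\theta(\mu|_Q)$ for dyadic $Q\subset\R^{2d}$. Proposition \ref{decay} applies to each of the product measures $\mu|_Q$. Summing over scales, we see that for almost every $\theta$ all the $\lambda_{Q,\theta}$ are $L^1$ functions, and
\[
\int\|\lambda_{Q,\theta}-\lambda_{Q,\theta}*\phi_\delta\|_{L^1}\,d\theta\lesssim\delta^c.
\]
Take $\delta=\rho^C$, where $C$ is an integer with $cC\ge2d+1$. Apply Proposition \ref{bounded} with $\kappa=\rho^\gamma$ and with $\eps/C$ in place of $\eps$. For $Q$ of side $\rho$, we find that $\lambda_{Q,\theta}$ is the sum of a function bounded by $C_1\rho^{\gamma-\eps}$ and an error $e_{Q,\theta}$, where
\[
\sum_Q\int\|e_{Q,\theta}\|_{L^1}\,d\theta\lesssim\rho^{c'}
\]
for some $c'>0$. Wherever $\lambda_{Q,\theta}>2C_1\rho^{\gamma-\eps}$, we have $\lambda_{Q,\theta}\le2|e_{Q,\theta}|$. By Borel--Cantelli, for $\mu\times d\theta$-almost every $(w,\theta)$, all sufficiently small dyadic $Q\ni w$ satisfy
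\[
\lambda_{Q,\theta}(\pi_\theta w)\le2C_1\side(Q)^{\gamma-\eps}.
\]
Now disintegrate $\mu=\int\mu_{\theta,z}\,dz$ along $\pi_\theta$, so that $\mu_{\theta,z}(Q)=\lambda_{Q,\theta}(z)$. For almost every $\theta$ and a set of $z$ of positive measure, $\mu_{\theta,z}$ is nonzero and has lower local dimension at least $\gamma-\eps$ almost everywhere. It is carried by $\{(x,y)\in A\times B:x=\theta y+z\}$, a bi-Lipschitz copy of $A\cap(\theta B+z)$. This proves Theorem \ref{inter}, up to the two propositions.

\section{Entropy along a sequence of scales}

We prove both propositions by contradiction, along a sequence $\delta\to0$. The pigeonholing is handled by Hrushovski's coarse pseudofinite dimension \cite{H}. See \cite[\S2]{BB} for an exposition, including properties (H1)--(H3) below.

Fix a non-principal ultrafilter. Every object is now a sequence indexed like $\delta$, and all statements, limits and $o(1)$ terms are taken along the ultrafilter. Fix a countable first-order language, with constants for $\delta$ and the given data, in which all our constructions and choices can be expressed. (Set theory with a well-ordering will do.) A set is \emph{definable from $c$} if it is given by a single formula with parameter $c$. Put
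\[
H(a\mid c)=\inf\Big\{\lim\frac{\log\#S}{\log(1/\delta)}:\ a\in S,\ S\text{ definable from }c\Big\}.
\]

A \emph{point} of a bounded manifold means a point of a fixed $\delta$-net, and computed points are rounded to the net. For $0\le n\le1$ we write $a[n]$ for $a$ rounded at scale $\delta^n$. In Euclidean space this is the dyadic cube of about that size containing $a$. We write $a\doteq b$ if $|a-b|\le\delta^{1-o(1)}$; such errors never affect $H$. Replacing $\delta$ by $\delta^\ell$ divides entropies by $\ell$.

\smallskip\noindent
(H1) \emph{Chain rule.} We have $H(a,b\mid c)=H(a\mid c)+H(b\mid a,c)$, and conditioning does not increase $H$. Thus $I(a;b\mid c)=H(a\mid c)-H(a\mid b,c)$ obeys the usual rules for mutual information. We say that $a$ is \emph{determined} by $c$ if $H(a\mid c)=0$, and that $a,b$ are \emph{independent over} $c$ if $I(a;b\mid c)=0$.

\smallskip\noindent
(H2) \emph{Copies.} Given $a$ and $c$, there is $a'$ which satisfies the same formulas over $c$ as $a$ and is independent over $c$ of all objects introduced so far. We call it a \emph{copy of $a$ over $c$}. Note that $H(a[n]\mid c)>0$ forces $|a-a'|>\delta^n$.

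\smallskip\noindent
(H3) \emph{Compactness.} A countable list of formulas can be satisfied if each finite sublist can. A lower bound $H(a\mid c)\ge h$ is such a list. So suprema of conditional entropies, under constraints of this kind, are attained.

\smallskip\noindent
(H4) \emph{Generic points.} Let $X$ be a bounded open piece of a connected real algebraic manifold. A point $a\in X$ is \emph{generic over $c$} if $H(a\mid c)=\dim X$. Such points exist over any $c$. (For $O(d)$ we work in either component.) Sublevel sets of polynomials have polynomially small measure. Hence a generic point satisfies $|\mathcal P(a)|\ge\delta^{o(1)}\sup_X|\mathcal P|$ for every polynomial $\mathcal P$ of bounded degree definable from $c$. Applied to Jacobians, this shows that a fixed rational map whose image has nonempty interior takes generic points to generic points.

\smallskip\noindent
(H5) \emph{Typical points.} Suppose that the data include a measure of mass at most one on a set of $\delta^{-O(1)}$ elements. A point is \emph{typical} if it lies in no definable set of measure $\le\delta^\eta$, for any fixed $\eta>0$. By (H3), every definable set of measure $\delta^{o(1)}$ contains a typical point. For any definable partition, the cell $C$ of a typical point has measure $\delta^{H(C)+o(1)}$. Indeed, at most $\delta^{-h}$ cells have measure $\ge\delta^h$, while any $\delta^{-h}$ cells of measure $\le\delta^{h+\eta}$ have total measure $\le\delta^\eta$.

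\smallskip
The theorems of \cite{WZ} and \cite{RW} enter through the next two lemmas, which are proved in the Appendix.

\begin{lemma}\label{kakeya}
Let $\Gamma=\{(\tau,A+\tau B):|\tau|\le1\}\subset\R\times\R^2$, with $A,B$ bounded, and let $p\in\Gamma$ satisfy $H(p\mid\Gamma,c)=1$. Then there are $0\le\beta\le\alpha\le1$ and a rectangular prism $W\supset\Gamma$, of dimensions $\delta^{\alpha+o(1)}\times\delta^{\beta+o(1)}\times O(1)$, such that
\[
I(\Gamma;W\mid c)\le\alpha+\beta-3+H(p\mid c).
\]
By \textup{(H2)} we always take $W$ independent of all other objects over $(\Gamma,c)$.
\end{lemma}

\begin{lemma}\label{proj}
Let $d=2m$, $m-1<u\le m$ and $s\ge u$, and put $\varrho=\min\{(s+u)/2,m\}$. For each $\eps>0$ there is $\eta>0$ with the following property. Let a bounded point $X\in\R^d$ and $\omega\in S^{d-1}$ be independent over $c$, with
\[
H(X[n]\mid c)\ge sn-\eta,\qquad H(\omega[n]\mid c)\ge un\qquad(0\le n\le1).
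\]
Then $H(\pi_{\omega^\perp}X\mid\omega,c)\ge\varrho-\eps$ and $H(\omega\cdot X\mid\omega,c)\ge\varrho-(m-1)-\eps$.
\end{lemma}

Here and below, $\pi_V$ denotes orthogonal projection onto a subspace $V$.

\section{Proof of Proposition \ref{bounded}}

We prove the following entropy version.

\begin{proposition}\label{entropy}
Let $d\ge2$. Let $x,y\in[0,1)^d$ be independent, and let $\theta\in O(d)$ be generic over $w=(x,y)$. Put $z=\pi_\theta w$, $F(n)=H(w[n])$ and $f(n)=F(n)-dn$. Then
\[
H(w[a],z[t]\mid\theta)\ge dt+\min_{[a,t]}f\qquad(0\le a\le t\le1).
\]
\end{proposition}

To deduce Proposition \ref{bounded}, round $w$ and $\theta$ at scale $\delta$. For each $\theta$, partition the points $w$ according to their $\rho$-cube and the rounded value of $\pi_\theta w$. Let $Z_\theta$ be the union of the cells of mass greater than $\kappa\delta^{d-\eps/2}$. The asserted bound outside $Z_\theta$ is then clear.

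If no $\eta$ works, then $\int\mu(Z_\theta)\,d\theta\ge\delta^{o(1)}$ along some sequence of data. In that case $\rho=\delta^{a+o(1)}$ and $\kappa=\delta^{h+o(1)}$ with $h$ finite. Choose $(w,\theta)$ typical for $\mu\times d\theta$, with $w\in Z_\theta$. By (H5), $x$ and $y$ are independent, $\theta$ is generic over $w$, and $f\ge h$ on $[a,1]$. Also by (H5), $H(w[a],z\mid\theta)\le d+h-\eps/2$. This contradicts Proposition \ref{entropy}.

We shall need one fact from linear algebra.

\begin{lemma}\label{det}
Let $V\subset\R^d\times\R^d$ be a $d$-dimensional subspace, and let $\theta$ be generic over $V$. Suppose that $|\pi_\theta\zeta|\le\delta^\eta$ for some unit vector $\zeta\in V$ and some fixed $\eta>0$. Then $|x|,|y|\ge\frac12|(x,y)|$ for all $(x,y)\in V$.
\end{lemma}

\begin{proof}
By the cosine--sine decomposition, $V=\{(O_1Cv,O_2Sv):v\in\R^d\}$. Here $O_1,O_2$ are orthogonal, $C=\operatorname{diag}(\cos\alpha_i)$ and $S=\operatorname{diag}(\sin\alpha_i)$, with $0\le\alpha_i\le\pi/2$. Put $\mathcal P(\vartheta)=\det(O_1C-\vartheta O_2S)$, so that $|\mathcal P(\theta)|\lesssim\delta^\eta$. Suppose that $\min\{\cos\alpha_1,\sin\alpha_1\}\le1/2$. One of the matrices $\vartheta=O_1\operatorname{diag}(\pm1,-1,\dots,-1)O_2^{-1}$ lies in the component of $\theta$, and it satisfies
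\[
|\mathcal P(\vartheta)|\ge|\cos\alpha_1-\sin\alpha_1|\prod_{i>1}(\cos\alpha_i+\sin\alpha_i)\ge\tfrac13 .
\]
This contradicts (H4). The same argument applies to every $\alpha_i$.
\end{proof}

\step{Step 0: an extremal counterexample.}
With $w$ fixed, put
\[
D(a,t)=\sup\big\{dt-H(w[a],z[t]\mid\theta):\ \theta\text{ generic over }w\big\}.
\]
This function is Lipschitz, and $D(n,n)=-f(n)$. Suppose that Proposition \ref{entropy} fails on some interval. Among its subintervals that maximize $D$, choose a shortest one, $[a,t]$; then $a<t$. Add $w[a]$ to the data, magnify this cube to unit size, and replace $\delta$ by $\delta^{t-a}$. Independence of $x$ and $y$ is preserved. Also, $D$ changes by an increasing affine map, since generic rotations can be rounded, or refined generically. So we may assume that
\begin{equation}\label{extremal}
D(a,t)<D_0:=D(0,1)\qquad\text{whenever }(a,t)\ne(0,1).
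\end{equation}
In particular $D_0>D(0,0)=0$.

Write $g=(\theta,z)$ and $M=F(1)-d+D_0$. Every generic $\theta$ satisfies $H(w\mid g)\le M$. By (H3), equality holds for some $\theta$; call these \emph{extremal}. For extremal $\theta$ and $a>0$, \eqref{extremal} gives $H(w[a]\mid g)\ge D_0-D(a,1)>0$. Consequently:
\begin{equation}\label{sep}
\text{if $w'$ is a copy of $w$ over $(g,c)$ and $H(w\mid g,c)\ge M$, then }|x'-x|\ge\delta^{o(1)}.
\end{equation}
Indeed, such a $w'$ is independent of $w$ over $g$, and $x'-x\doteq\theta(y'-y)$.

\step{Step 1: a slab.}
Let $\theta$ be extremal. Choose a generic $2$-plane $P\subset\R^d$ and identify it with $\mathbb C$. Write $\theta\doteq R_\varphi\theta_0$, where $R_\varphi$ is the rotation of $P$ by an angle $|\varphi|\le1$. Here $\theta_0$ is taken from a definable list with boundedly many representatives for each rounded coset of $SO(P)$. Then $(P,\theta_0)$ is independent of $w$, and $\varphi$ is generic over $(w,P,\theta_0)$. Put
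\[
c=(P,\theta_0,\pi_{P^\perp}z),\qquad h=H(\pi_{P^\perp}z\mid P,\theta_0).
\]
Note that $\pi_{P^\perp}z$ does not depend on $\varphi$.

With $\xi=\pi_Px$, $\xi'=\pi_P\theta_0y$ and $\tau=\tan(\varphi/2)$, we have
\[
(1-i\tau)\pi_Pz\doteq A+\tau B,\qquad A=\xi-\xi',\quad B=-i(\xi+\xi').
\]
Let $\Gamma(w)$ be the segment with these parameters, and let $p=(\tau,A+\tau B)$. Then
\[
H(p\mid c)=1+d-D_0-h,\qquad H(w\mid c,\varphi)=F(1)-h .
\]
Lemma \ref{kakeya} gives a prism $W\supset\Gamma(w)$ such that $\varphi$ is generic over $(w,c,W)$ and
\[
H(w\mid c,\theta,W)\ge F(1)-(d-2)-\alpha-\beta+D_0.
\]
The slice of $W$ at height $\tau$ is covered by $\delta^{\beta-\alpha-o(1)}$ balls of radius $\delta^\alpha$. Hence
\begin{equation}\label{prism}
H(w\mid c,\theta,W,z[\alpha])\ge F(1)-(d-2)-2\alpha+D_0 .
\end{equation}

We claim that $\alpha=1$ and $\beta=0$. Let $w'$ be a copy of $w$ over $(c,\theta,W,z[\alpha])$, and put $z'=\pi_\theta w'$. Define $a,t$ by $|w-w'|=\delta^{a+o(1)}$ and $|z-z'|=\delta^{t+o(1)}$, truncating both exponents at $1$. Then $a\le t$ and $t\ge\alpha$. Since $w$ and $\theta$ determine $w'[a]$ and $z'[t]$,
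\[
H(w'\mid w,\theta)\le F(1)-dt+D(a,t).
\]
Since $z-z'$ lies within $O(\delta)$ of $P$, which is generic over $(w,\theta)$,
\[
I(w';P\mid w,\theta)\ge(d-2)(1-t).
\]
Subtracting, we get $H(w'\mid w,\theta,P)\le F(1)-(d-2)-2t+D(a,t)$.

Compare this with \eqref{prism} and \eqref{extremal}. All the inequalities must be equalities. Thus $(a,t)=(0,1)$, $\alpha=1$, and $P$ is generic over $(w,w',\theta)$. By (H4), $|\pi_P(x-x')|\ge\delta^{o(1)}$. But $\Gamma(w)$ and $\Gamma(w')$ both lie in $W$, so their parameters differ by at most $\delta^{\beta-o(1)}$. Hence $\beta=0$.

So $W$ is a slab of thickness $\delta^{1-o(1)}$, and \eqref{prism} reads
\begin{equation}\label{slab}
H(w\mid g,c,W)\ge M.
\end{equation}
For any two segments in $W$, the differences of the parameters $A$, and those of the parameters $B$, are parallel to one fixed direction up to $\delta^{1-o(1)}$. Now $\operatorname{Im}(\overline AB)=|\xi'|^2-|\xi|^2$. Therefore
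\begin{equation}\label{null}
|x'-x''|^2\doteq|y'-y''|^2
\end{equation}
whenever $w'$ and $w''$ give the same value of $c$ and $\Gamma(w'),\Gamma(w'')\subset W$.

\step{Step 2: the fiber is collinear.}
Let $\Lambda\subset\R^{2d}$ be a line with direction $\zeta=(\omega,\omega')$, where $|\omega|=1$. Call $\Lambda$ an \emph{axis} for a generic $\theta$ if
\[
\dist(w,\Lambda)\doteq0,\qquad\omega\doteq\theta\omega',\qquad H(w\mid\theta,\Lambda)\ge M.
\]
In that case $(\theta,\Lambda)$ determines $z$, so $\theta$ is extremal. Moreover, \emph{$\Lambda$ is determined by $g$}. To see this, let $w'$ be a copy of $w$ over $(g,\Lambda)$. By \eqref{sep} the pair $(w,w')$ determines $\Lambda$, so $2M\ge H(w,w'\mid g)\ge H(\Lambda\mid g)+2M$.

Every extremal $\theta$ has an axis. Take two successive copies $w',w''$ of $w$ over $(g,c,W)$. By \eqref{slab}, the triple $(w,w',w'')$ is independent of $P$ over $g$. So $P$ is generic over this triple and $\theta$. Since $\pi_\theta w'\doteq\pi_\theta w$, the parameters $B$ of $w'$ and $w$ differ by $-i(1+e^{-i\varphi})\pi_P(x'-x)$, and likewise for $w''$. All three segments lie in $W$, so
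\[
\pi_P(x'-x)\wedge\pi_P(x''-x)\doteq0 .
\]
By (H4), $(x'-x)\wedge(x''-x)\doteq0$. By \eqref{sep}, the line through $w'$ and $w''$ is an axis.

\step{Step 3: we may assume that $H(\Lambda\mid w)=d-1$.}
It suffices to find $\widetilde\theta$, generic over $w$, which is also generic over $(w,\Lambda)$ in the coset $\{\vartheta:\vartheta\omega'\doteq\omega\}$. For then $\widetilde\theta$ is independent of $w$ over $\Lambda$, so $\Lambda$ is an axis for $\widetilde\theta$. Hence $\Lambda$ is determined by $(w,\widetilde\theta)$, and
\[
\tbinom d2=H(\widetilde\theta\mid w)=H(\Lambda\mid w)+\tbinom{d-1}2 .
\]

If $d=2$, take $\widetilde\theta=\theta$. If $d\ge3$, choose a generic $3$-space $P_3$, and let $R$ be a rotation of the plane $P_3\cap\omega^\perp$ by a small generic angle. We claim that $R\theta$ is generic over $w$.

Let $c'$ consist of $w$, $P_3$ and the rounded coset $SO(P_3)\theta$. This coset is a copy of $\mathbb{RP}^3$, in which cosets of one-parameter subgroups are lines. In a suitable affine chart, $\theta$ is a point generic over $c'$, and $R\theta$ is a generic point of a segment $\Gamma$ through $\theta$. Let $W'$ be the prism given by Lemma \ref{kakeya}. Since $\theta\in W'$,
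\[
\alpha+\beta\le I(\theta;W'\mid c')\le I(\Gamma;W'\mid c')\le\alpha+\beta-3+H(R\theta\mid c').
\]
Thus $H(R\theta\mid c')=3$. It follows that $H(P_3,R\theta\mid w)=H(P_3,\theta\mid w)$, which proves the claim.

Repeat this operation $d$ times. Each $R$ is a generic planar rotation of $\omega^\perp$, and every rotation of $\omega^\perp$ is a product of $d$ planar ones. By (H4), the product of the $R$'s is generic in $SO(\omega^\perp)$. This produces $\widetilde\theta$, which we rename $\theta$.

\step{Step 4: the contradiction.}
Apply Step 1 to this $\theta$, and let $(\theta^*,\Lambda^*)$ be a copy of $(\theta,\Lambda)$ over $(w,c,W)$. Write $\zeta^*$ for the direction of $\Lambda^*$, and put
\[
\mathcal B\big((x,y),(x',y')\big)=x\cdot x'-y\cdot y'.
\]
A copy of $w$ over $(g,c,W,\Lambda)$ differs from $w$ by a multiple of $\zeta$. By \eqref{slab} and \eqref{sep}, and because $g$ determines $\Lambda$, this multiple has size $\delta^{o(1)}$. The same holds for $\theta^*$ and $\zeta^*$. Apply \eqref{null} to these two points and $w$, and polarize. This gives
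\begin{equation}\label{orth}
\mathcal B(\zeta,\zeta^*)\doteq0 .
\end{equation}

Next, \emph{$\theta$ is generic over $(w,\Lambda^*)$}. Indeed, by Step 3, $\theta^*$ is generic over $(w,\Lambda^*)$ in the coset defined by $\zeta^*$. Also $\theta\doteq R_{\varphi-\varphi^*}\theta^*$, where $(P,\varphi-\varphi^*)$ is generic over $(w,\Lambda^*,\theta^*)$. Planar rotations act transitively on the sphere, so (H4) applies to the product.

Take $d$ successive copies $(\theta_j,\Lambda_j)$ of $(\theta^*,\Lambda^*)$ over $(w,\theta,\Lambda)$, with directions $\zeta_j$. Then $(\theta,\Lambda),\Lambda_1,\dots,\Lambda_d$ are jointly independent over $w$. Consequently $\theta_j$ is generic over $(w,\Lambda_1,\dots,\Lambda_{j-1})$. The span of $\zeta_1,\dots,\zeta_{j-1}$ lies in a $d$-dimensional subspace, definable from these vectors, which contains a nonzero vector $(0,e)$. Since $\pi_{\theta_j}\zeta_j\doteq0$, Lemma \ref{det} shows that $\zeta_j$ is at distance at least $\delta^{o(1)}$ from this span. Hence $|\zeta_1\wedge\dots\wedge\zeta_d|\ge\delta^{o(1)}$.

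Let $V$ be the $\mathcal B$-orthogonal complement of $\zeta_1,\dots,\zeta_d$. By \eqref{orth}, $\dist(\zeta,V)\doteq0$. As $\theta$ is generic over $V$, Lemma \ref{det} shows that $V$ is a Lipschitz graph over each factor of $\R^d\times\R^d$.

Finally, let $w'$ be a copy of $w$ over $(g,\Lambda)$. The pair $(w,w')$ determines $\Lambda$, so
\[
H(w'\mid w,V)\ge H(\Lambda\mid w,V)+M=d-1+M .
\]
On the other hand, $\dist(w'-w,V)\doteq0$. So, given $w$ and $V$, each of $x'$ and $y'$ determines $w'$. Because $x$ and $y$ are independent,
\[
H(w'\mid w,V)\le\min\{H(x),H(y)\}\le\tfrac12F(1)=\tfrac12(d+M-D_0).
\]
Thus $d-2+M+D_0\le0$. This is impossible, since $M\ge0$ and $D_0>0$. \qed

\section{Proof of Proposition \ref{decay}}

\subsection{Intersections do not lie near lines}
We keep the notation of Proposition \ref{entropy}, with $g=(\theta,z)$. Put $F_1(n)=H(x[n])$ and $F_2(n)=H(y[n])$.

\begin{proposition}\label{lines}
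Let $d=2m$ and $s>m$, and suppose that $F_1(n),F_2(n)\ge sn$ on $[0,1]$. If $L\subset\R^d$ is a line with $\dist(x,L)\doteq0$, then $H(w\mid g,L)<f(1)$.
\end{proposition}

\begin{proof}
Suppose not. Put $f_*(n)=\min_{[n,1]}f$, and call $n$ a \emph{record} if $f_*(n)=f(n)$. Since $f(n)\ge(2s-d)n$, there are positive records arbitrarily close to $0$.

Proposition \ref{entropy} gives $H(z[n]\mid\theta)=dn$, and hence $H(w[n]\mid\theta[n],z[n])=f(n)$. It also gives $H(w[n]\mid g)\ge f_*(n)$. Together these yield $H(w[n]\mid g)=f_*(n)$. In particular $H(w\mid g)=f(1)$, so $L$ is independent of $w$ over $g$, and
\begin{equation}\label{fiber}
H(w[n]\mid g,L)=f_*(n).
\end{equation}

Let $\omega$ be the direction of $L$ and put $\omega'=\theta^{-1}\omega$. Suppose that $a\in[0,1)$ satisfies $f_*(n)>f_*(a)$ for all $n>a$, and let $\widetilde w$ be a copy of $w$ over $(w[a],g,L)$. By \eqref{fiber},
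\begin{equation}\label{pair}
\widetilde x-x\doteq h\omega,\qquad\widetilde y-y\doteq h\omega',\qquad|h|=\delta^{a+o(1)} .
\end{equation}
Put $u(n)=H(\omega[n]\mid w)$ and $v(n)=H(\omega'[n]\mid w)$. Since $\theta\omega'=\omega$ and $\theta$ is generic over $w$,
\begin{equation}\label{uv}
u(n)+v(n)\ge H(\omega[n],\omega'[n]\mid w)\ge(d-1)n .
\end{equation}
Let $\lu,\uu$ be the lower and upper limits of $u(n)/n$ as $n\to0$, and define $\lv,\uv$ likewise. We shall derive incompatible inequalities for these four numbers.

\step{Step 1: the top scales.}
Take $a=0$ in \eqref{pair}, and let $n$ be a record. The pair $(x[n],\widetilde x[n])$ determines $\omega[n]$, so
\[
F_1(n)\ge H(\widetilde x[n]\mid w)\ge u(n)+f(n).
\]
Thus $u(n)\le dn-F_2(n)\le(d-s)n$. By symmetry,
\begin{equation}\label{top}
\lu<m,\qquad\lv<m .
\end{equation}
For the same $n$,
\[
2f(n)\ge H(w[n],\widetilde w[n]\mid\theta[n],z[n])\ge H(\omega[n]\mid\theta[n],z[n])+2f(n).
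\]
So $\omega[n]$ and $\omega'[n]$ are determined by $(\theta,w[n])$.

Fix a record $n_0>0$ with $f_*(n_0)<f_*(1)$. Since $x$ is independent of $(\theta,y)$, it follows that $x$ is independent of $\omega[n_0]$ over $x[a]$ for every $a\ge n_0$. The same holds for $y$ and $\omega'[n_0]$.

\step{Step 2: a regular range of scales.}
For $I=[a,b]\subset[n_0,1]$, put
\[
T_1(I)=H\big(x[b]\ \big|\ x[a],\ \omega[n_0],\ (\pi_{\omega[n_0]^\perp}x)[b]\big),
\]
and define $T_2$ in the same way from $y$ and $\omega'$. When $|I|\le n_0$, the independence just proved allows us to replace $\omega[n_0]$ by $\omega[\,|I|\,]$. We have $0\le T_i(I)\le|I|$, and $T_i$ is subadditive by the chain rule.

By Lemma \ref{diff} in the Appendix, we can choose $a\in(n_0,1)$ with the following properties.
\begin{itemize}
\item The functions $F_1,F_2,f_*$ are differentiable at $a$, with derivatives $s_1,s_2,\sigma$, and $\sigma>0$.
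\item There are numbers $t_i$ with $T_i(I)=t_i|I|+o(\ell)$ as $\ell\to0$, uniformly for $I\subset[a,a+\ell]$.
\end{itemize}
Then $a$ is a record, and $s_1+s_2=d+\sigma$. By \eqref{fiber}, $t_1,t_2\ge\sigma$.

We claim that
\begin{equation}\label{bush}
\uu\le s_1-t_1,\qquad\uv\le s_2-t_2 .
\end{equation}
Let $\widehat x$ be a copy of $x$ over the conditioning data in $T_1([a,a+\ell])$. Write $|\widehat x-x|=\delta^{a+n+o(1)}$, truncating $n$ at $\ell$. Then
\[
T_1([a,a+\ell])=H(\widehat x[a+\ell]\mid x,\omega[n_0])\le T_1([a+n,a+\ell]).
\]
Since $t_1>0$, this forces $n=o(\ell)$. Now $x$ and $\widehat x[a+\ell]$ determine $\omega[\ell-n]$. Hence
\[
s_1\ell+o(\ell)\ge H(\widehat x[a+\ell]\mid x)\ge u(\ell)+t_1\ell-o(\ell),
\]
which gives \eqref{bush}.

Put
\[
\varrho_1=\min\{(s_1+\lu)/2,\,m\},\qquad\varrho_2=\min\{(s_2+\lv)/2,\,m\}.
\]
By \eqref{top} and \eqref{bush}, $\varrho_1>\lu$ and $\varrho_2>\lv$. Apply Lemma \ref{proj} to the magnification of $x$ in its cube $x[a]$, at scale $\delta^\ell$, with any exponent $u$ slightly below $\lu$. Letting $\ell\to0$, we get
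\begin{equation}\label{tube}
\lu>m-1\ \Longrightarrow\ s_1-t_1\ge\varrho_1 .
\end{equation}

\step{Step 3: counting pairs.}
We claim that
\begin{equation}\label{sphere}
\lv>m-1\ \Longrightarrow\ s_1-t_1\le\lu+m-\varrho_2 .
\end{equation}
Take $\widetilde w$ as in \eqref{pair}, for our chosen $a$. The points $w$ and $\widetilde w[a+\ell]$ determine $\omega[\ell]$ and $\omega'[\ell]$. By \eqref{uv} and \eqref{fiber},
\begin{equation}\label{lower}
H(\widetilde w[a+\ell]\mid w)\ge(d-1+\sigma)\ell-o(\ell)=(s_1+s_2-1)\ell-o(\ell).
\end{equation}
Given $w$ and $\omega[\ell]$, the point $\widetilde x$ lies in a known tube of length $\delta^a$ and width $\delta^{a+\ell}$. Therefore
\begin{equation}\label{upper1}
H(\widetilde x[a+\ell]\mid w)\le u(\ell)+t_1\ell+o(\ell).
\end{equation}

Given $w$ and $\widetilde x[a+\ell]$, we know $|\widetilde y-y|$ up to $O(\delta^{a+\ell})$. Put $\ell_j=2^{-j}\ell$ for $j\ge1$, and suppose that $\widetilde y[a+\ell_j]$ is also known. Then $\omega'[\ell_j]$ is determined. Inside this cube, a sphere about $y$ of radius $\delta^{a+o(1)}$ stays within $\delta^{a+2\ell_j-o(1)}$ of a hyperplane normal to $\omega'[\ell_j]$. So the coordinate of $\widetilde y$ along $\omega'[\ell_j]$ is determined at scale $\delta^{a+2\ell_j}$.

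The pair $(\widetilde y,\omega')$ satisfies the same formulas as $(y,\omega')$. We may thus apply the second conclusion of Lemma \ref{proj} on the range $[a+\ell_j,a+2\ell_j]$. It shows that the remaining entropy of $\widetilde y[a+2\ell_j]$ is at most $(s_2-\varrho_2+m-1)\ell_j+o(\ell_j)$. Summing over $j$,
\begin{equation}\label{upper2}
H(\widetilde y[a+\ell]\mid w,\widetilde x[a+\ell])\le(s_2-\varrho_2+m-1)\ell+o(\ell).
\end{equation}
Combine \eqref{lower}--\eqref{upper2}, and let $\ell\to0$ with $u(\ell)/\ell\to\lu$. This proves \eqref{sphere}. Both \eqref{tube} and \eqref{sphere} also hold with the roles of $x$ and $y$ exchanged.

\step{Step 4: conclusion.}
By \eqref{uv} and \eqref{bush},
\[
\lu\ge d-1-\uv\ge d-1-s_2+\sigma=s_1-1,
\]
and similarly $\lv\ge s_2-1$. Since $s_1+s_2>2m$, we may assume that $\lv>m-1$. Then \eqref{uv}, \eqref{bush} and \eqref{sphere} give
\[
2m-1-\lv\le\uu\le s_1-t_1\le\lu+m-\varrho_2<\lu+m-\lv .
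\]
So $\lu>m-1$ as well. Now \eqref{tube}, \eqref{sphere} and their symmetric forms yield
\[
\varrho_1+\varrho_2\le m+\min\{\lu,\lv\}.
\]
Since $\varrho_1>\lu$ and $\varrho_2>\lv$, neither $\varrho_i$ equals $m$. Hence
\[
\varrho_1+\varrho_2=m+\tfrac12(\sigma+\lu+\lv)>m+\min\{\lu,\lv\},
\]
a contradiction.
\end{proof}

\subsection{Orthogonality}
Suppose that Proposition \ref{decay} fails. Then, along a sequence of scales and measures,
\begin{equation}\label{fail}
\int\|(\pi_\theta\mu)*\psi_\delta\|_{L^1}\,d\theta\ge\delta^{o(1)} .
\end{equation}

We first regularize. Let $N=\log_2(1/\delta)$ and $J=\lceil\log N\rceil$. Sort the points of $[0,1)^d$ by the integer parts of $\log_2\mu_i(Q)$, where $Q$ runs over their dyadic cubes of generations $\lfloor jN/J\rfloor$, $0\le j\le J$. Discard the cubes of mass less than $\delta^{2d}$. There remain $\delta^{-o(1)}$ classes. So \eqref{fail} persists after each $\mu_i$ is restricted to a suitable class, which then has mass $\delta^{o(1)}$.

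This gives functions $F_i(n)\ge sn$ with the following property, uniformly in $n\in[0,1]$. The measure $\mu_i$ is carried by $\delta^{-F_i(n)-o(1)}$ cubes of side $\delta^n$, each of mass at most $\delta^{F_i(n)-o(1)}$. By (H5), $F_1$ and $F_2$ are the entropy functions of every typical $(x,y)$.

The function $f(n)=F_1(n)+F_2(n)-dn$ satisfies $(2s-d)n\le f(n)\le dn$. Let $b$ minimize $f$ on $[\frac{2s-d}{2d},1]$. Then $0<b\le1/2$, and $f\ge f(b)$ on $[b,1]$. Choose a dyadic $\rho\ge\delta^{1/2}$ comparable to $\delta^b$. Let $\mathcal Q$ be the family of dyadic $\rho$-cubes in $\R^{2d}$ that carry $\mu$.

Fix $\eps>0$ and put $K=\delta^{-f(b)+(d+4)\eps}$. For each $\theta_0\in O(d)$ we remove two parts of $\mu$.
\begin{enumerate}
\item[(i)] Remove the set $Z_{\theta_0}$ of Proposition \ref{bounded}, taken with $\kappa=\delta^{f(b)-\eps}$.
\item[(ii)] Round $\theta_0$ to the net. Group the cubes of $\mathcal Q$ according to the dyadic $\rho$-cube $\Omega\subset\R^d$ that contains the image of their center under $\pi_{\theta_0}$. Suppose that some line $L$ passes within $\rho$ of the $x$-components of the centers of more than $K$ remaining cubes of one group. Then remove these cubes and label them with $L$. Repeat for as long as possible.
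\end{enumerate}
Write $\mu_Q$ for what remains of $\mu$ in $Q$, and put $U_Q=(\pi_\theta\mu_Q)*\psi_\delta$. Let $\chi(\theta)$ be a smooth probability density adapted to the ball of radius $\delta/\rho\le\rho$ about $\theta_0$. We claim that
\begin{equation}\label{good}
\int\chi(\theta)\Big\|\sum_QU_Q\Big\|_{L^1}\,d\theta\lesssim\delta^\eps .
\end{equation}

For $\theta$ in this ball, $\pi_\theta-\pi_{\theta_0}$ varies by $O(\delta)$ on each $Q$. So (i) gives $\|U_Q\|_\infty\lesssim\delta^{f(b)-2\eps}$, and hence
\begin{equation}\label{single}
\|U_Q\|_2^2\lesssim\delta^{f(b)-2\eps}\mu(Q).
\end{equation}

Next fix a group $\Omega$, and expand $\int\chi\,\|\sum_{Q\in\Omega}U_Q\|_2^2\,d\theta$ by Plancherel. For a frequency $|\xi|\approx\delta^{-1}$, the term indexed by $(Q,Q')$ is an average of
\[
\int\chi(\theta)\,e^{-2\pi i\xi\cdot(x-x'-\theta(y-y'))}\,d\theta,\qquad w\in Q,\ w'\in Q' .
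\]
Here $\theta(y-y')=x-x'+O(\rho)$. The gradient of the phase in $\theta$ has size comparable to $|\xi\wedge\theta(y-y')|$. After the ball is rescaled to unit size, the higher derivatives of the phase are $O(\delta/\rho^2)=O(1)$. By integration by parts, the integral is $O(\delta^{100d})$ unless $x-x'$ lies within $\delta^{-\eps}\rho$ of the line $\R\xi$.

By (ii), for each $\xi$ and $Q$ this leaves only $O(\delta^{-(d-1)\eps}K)$ cubes $Q'$. The Cauchy--Schwarz inequality and \eqref{single} now give
\[
\int\chi\,\Big\|\sum_{Q\in\Omega}U_Q\Big\|_2^2\,d\theta\lesssim\delta^{3\eps}\sum_{Q\in\Omega}\mu(Q)+\delta^{10d}.
\]
Up to a negligible tail, $\sum_{Q\in\Omega}U_Q$ lives on a ball of radius $O(\rho)$, and there are $O(\rho^{-d})$ groups. Two more applications of Cauchy--Schwarz yield \eqref{good}.

Take the densities $\chi$ to be translates of one another, and average over $\theta_0$. By \eqref{fail} and \eqref{good}, the average mass removed is at least $\delta^{o(1)}$. Part (i) accounts for at most $\delta^\eta$ of it. So there is a typical pair $(w,\theta)$ removed in (ii). Let $\Omega$ be its group and $L$ its label. For each $\theta$, at most $\#\mathcal Q/K$ pairs $(\Omega,L)$ occur. Since $\Omega$ determines $z[b]$, this gives
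\[
H(w[b]\mid\theta,z[b],L)\ge f(b)-(d+4)\eps .
\]
As $\eps$ is arbitrary, (H3) provides a typical $(w,\theta)$ and a line $L$ within $O(\rho)$ of $x$ such that $H(w[b]\mid\theta,z[b],L)\ge f(b)$. Rounding everything at scale $\delta^b$, we contradict Proposition \ref{lines}. This proves Proposition \ref{decay}, and with it Theorems \ref{inter} and \ref{main}. \qed

\section{Open question}\label{sec open}

Does Theorem \ref{main} hold for odd $d\ge3$? Theorem \ref{sharp} shows that $d/2$ would again be optimal. The only part of our argument that uses parity is Proposition \ref{lines}, which is false for odd $d$. Two generic subspaces of dimension $(d+1)/2$ meet in a line, and they can carry sets of dimension greater than $d/2$. A set contained in such a subspace can be treated within it. The difficulty lies with sets that are close to such subspaces over some ranges of scales but not over others.

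\section{Appendix: Projection and differentiation lemmas}

We use the following two theorems.

\begin{theorem}[Wang--Zahl {\cite[Cor.~1.10]{WZ}}]\label{WZthm}
For every $\eps>0$ there is $K$ such that the following holds for small $\delta$. Let $\mathbb T$ be a family of essentially distinct $\delta$-tubes in the unit ball of $\R^3$. Suppose that each convex set $W$ contains at most $C_0|W|\#\mathbb T$ of them. If $Y(T)\subset T$ and $|Y(T)|\ge\lambda|T|$ for all $T\in\mathbb T$, then $|\bigcup Y(T)|\ge\delta^\eps\lambda^K/C_0$.
\end{theorem}

A nonempty family of dyadic $\delta$-squares is a \emph{$(\delta,s,C)$-set} if each ball of radius $\rho\ge\delta$ meets at most a fraction $C\rho^s$ of them. Dyadic $\delta$-tubes are identified with $\delta$-squares of (slope, intercept) pairs.

\begin{theorem}[Ren--Wang {\cite[Thm.~4.1]{RW}}]\label{RWthm}
For $s\in(0,2]$, $u\in(0,1]$ and $\eps>0$ there is $\eta>0$ such that the following holds for small $\delta$. Let $\mathcal S$ be a $(\delta,s,\delta^{-\eta})$-set of squares in $[0,1]^2$. Suppose that each of them meets all members of a $(\delta,u,\delta^{-\eta})$-set of $M$ tubes from a family $\mathcal T$. Then $\#\mathcal T\ge M\delta^{-\min\{s,(s+u)/2,1\}+\eps}$.
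\end{theorem}

\begin{proof}[Proof of Lemma \ref{kakeya}]
Put $h=H(\Gamma\mid c)$ and $D=3-H(p\mid c)$. We use a definable family of $\delta^{-O(1)}$ prisms, such that every bounded convex set containing one of our tubes lies in a prism of comparable volume.

Suppose that no prism $W\supset\Gamma$ satisfies $H(\Gamma\mid W,c)\ge h+D-\alpha-\beta$. By (H3), there are $\eps>0$ and finitely many formulas with the following property. For every prism $W\supset\Gamma$, one of these formulas defines from $(W,c)$ a set that contains $\Gamma$ and has at most $\delta^{-h-D+\eps}|W|$ elements. We may take the exponent to be rational. The set $\mathbb T$ of all segments with this property is then definable from $c$. Each prism $W$ contains $O(\delta^{-h-D+\eps}|W|)$ of its members.

Choose $S\ni p$, definable from $c$, with $\#S\le\delta^{D-3-\eta}$. Keep only those segments of $\mathbb T$ that pass within $O(\delta)$ of at least $\delta^{-1+\eta}$ points of $S$. The segment $\Gamma$ is kept, because $H(p\mid\Gamma,c)=1$. Hence at least $\delta^{-h+\eta}$ segments remain, and a fixed proportion of them give essentially distinct tubes. After a fixed rescaling, Theorem \ref{WZthm} with $\eps/2$ gives
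\[
\delta^{D-\eta}\gtrsim\delta^{\eps/2}\,\delta^{K\eta}\,\delta^{D-\eps+\eta}.
\]
This is false when $\eta$ is small.
\end{proof}

We next record a form of Marstrand's theorem. Let $X$ be a bounded point, let the vectors $e=(e_1,\dots,e_J)$ be jointly generic over $(X,c)$, and put $Y=((e_j\cdot X)[n_j])_{j\le J}$. Then
\begin{equation}\label{marstrand}
H(Y\mid e,c)\ge\min_{0\le n\le1}\Big\{H(X[n]\mid c)+\sum_j(n_j-n)_+\Big\}.
\end{equation}
Indeed, let $X'$ be a copy of $X$ over $(Y,e,c)$, and write $|X-X'|=\delta^{n+o(1)}$, truncating $n$ at $1$. Then
\[
H(X'\mid X,c)\le H(X\mid c)-H(X[n]\mid c),\qquad I(X';e\mid X,c)\ge\sum_j(n_j-n)_+ .
\]
Since $H(X'\mid X,e,c)=H(X\mid c)-H(Y\mid e,c)$, inequality \eqref{marstrand} follows.

\begin{proof}[Proof of Lemma \ref{proj}]
We suppress $c$, and put $u'=u-m+1$, $s'=\min\{s-m+1,2\}$ and $\varrho'=\varrho-m+1$. Then $\varrho'=\min\{s',(s'+u')/2,1\}$.

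We begin with a planar statement. Let $p\in\R^2$ and $\gamma\in\R$ be bounded and independent, with $H(p[n])\ge s'n-\eta$ and $H(\gamma[n])\ge u'n$ for all $n$. If $\eta$ is small, then
\begin{equation}\label{planar}
H(p^{(2)}-\gamma p^{(1)}\mid\gamma)\ge\varrho'-\eps/2 .
\end{equation}
To see this, let $T$ be the tube of slope $\gamma$ through $p$. Intersecting finitely many definable sets, we obtain a definable set of pairs, containing $(p,\gamma)$, with the following properties for all $n\in\eta\Z\cap[0,1]$.
\begin{itemize}
\item A $\delta^n$-square contains at most $\delta^{-H(p)+H(p[n])-\eta}$ of the points.
\item Each point is paired with at most $\delta^{-H(\gamma)+H(\gamma[n])-\eta}$ slopes from any $\delta^n$-interval.
\item At most $\delta^{-H(T)-\eta}$ tubes occur.
\end{itemize}
Keep the points that have at least $M=\lceil\delta^{-H(\gamma)+\eta}\rceil$ slopes. Our $p$ is kept, by independence, so at least $\delta^{-H(p)+\eta}$ points remain. Select $M$ slopes for each. After a fixed rescaling, Theorem \ref{RWthm} applies with constants $\delta^{-O(\eta)}$. It gives $H(T)\ge H(\gamma)+\varrho'-\eps/2$, which is \eqref{planar}.

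Now index coordinates by $0,\dots,2m-1$, so that the coordinate $0$ of $\omega$ is largest in absolute value. Choose a generic matrix $G$ near the identity, and write $G^{-1}\omega$ as a multiple of $(1,\gamma_1,\dots,\gamma_{2m-1})$. Put $\bar\gamma=(\gamma_1,\dots,\gamma_{m-1})$. Condition on the row $0$ of $G^{-1}$, and apply \eqref{marstrand} to the normalized vector $\omega$ and the rows $1,\dots,m$. This gives
\[
H(\bar\gamma,\gamma_m[n]\mid G)\ge m-1+u'n .
\]
Hence $G$ is generic over $\bar\gamma$, and $H(\gamma_m[n]\mid G,\bar\gamma)\ge u'n$.

Form $G_1$ from $G$ by adding to column $0$ the combination of columns $1,\dots,m-1$ with coefficients $\bar\gamma$. Since $X$ is independent of $(G,\omega)$, the matrix $G_1$ is generic over $(X,\bar\gamma)$. Moreover, $G_1^{-1}\omega$ is a multiple of
\[
(1,0,\dots,0,\gamma_m,\gamma_{m+1},\dots,\gamma_{2m-1}).
\]

For the first conclusion, let $\xi=G_1^{-1}X$, $p=(\xi_0,\xi_m)$ and $q=(\xi_1,\dots,\xi_{m-1})$. By \eqref{marstrand},
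\[
H(p[n],q\mid G,\bar\gamma)\ge m-1+s'n-\eta .
\]
So, over $(G,\bar\gamma)$, we have $H(q)\ge m-1-\eta$ and $H(p[n]\mid q)\ge s'n-\eta$. Apply \eqref{planar} to $p$ and $\gamma_m$ over $(G,\bar\gamma,q)$. By independence, conditioning on all of $\omega$ does not change these bounds. Given $(G,\omega)$, the projection $\pi_{\omega^\perp}X$ determines both $q$ and $\xi_m-\gamma_m\xi_0$. Its entropy is therefore at least $m-1+\varrho'-\eps$.

For the second conclusion, argue in the same way with $\xi=G_1^{T}X$, $p=(\xi_m,\xi_0)$ and $q=(\xi_{m+1},\dots,\xi_{2m-1})$. Given $(G,\omega,q)$, the number $\omega\cdot X$ determines $\xi_0+\gamma_m\xi_m$, whose entropy is at least $\varrho'-\eps$.
\end{proof}

The last lemma is a classical fact about interval functions.

\begin{lemma}\label{diff}
Let $T$ be a subadditive function on the closed subintervals of a compact interval, with $0\le T(I)\le|I|$. Then for almost every $a$ there is $t$ such that $T(I)=t|I|+o(\ell)$ as $\ell\to0$, uniformly for $I\subset[a,a+\ell]$.
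\end{lemma}

\begin{proof}
Let $T^*(I)$ be the supremum of $\sum T(I_j)$ over finite partitions of $I$. This function is additive and at most $|I|$, so it is the integral of a bounded function. The difference $S=T^*-T$ is nonnegative and superadditive, hence monotone. For each $\eps>0$ there is a partition on which the sum of $S$ is less than $\eps$.

Fix $\eta>0$, and consider the set of $a$ such that $S([a,a+\ell])>\eta\ell$ for arbitrarily small $\ell$. By Vitali's theorem, almost all of this set is covered by disjoint such intervals, each inside a member of the partition. Their total length is at most $\eps/\eta$, so the set is null. The conclusion holds at every remaining Lebesgue point of the density of $T^*$.
\end{proof}

\end{document}
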